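\documentclass[reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{problem}{Problem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}_h}
\newcommand{\supp}{\operatorname{supp}}

\title[Stable Allen--Cahn solutions on three-manifolds]{Stable solutions of the Allen--Cahn equation on three-manifolds\\ with nonnegative Ricci curvature are one-dimensional}
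\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete three-manifold with nonnegative Ricci curvature carries a nonconstant bounded stable solution of the Allen--Cahn equation only if it is the product of a surface and a line, and that the solution is then the heteroclinic along the line. No energy bound and no further geometric assumption is needed. The same method shows that every curved, asymptotically flat quantum layer in $\R^3$ has a bound state.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold without boundary. The Allen--Cahn equation on $M$,
\begin{equation}\label{eq:AC}
 -\Delta u+W'(u)=0,\qquad W(t)=\tfrac14(1-t^2)^2,
\end{equation}
describes the equilibria of the energy $\int(\frac12|\nabla u|^2+W(u))$, in which the phases $u=\pm1$ are separated by a diffuse interface. A solution is \emph{stable} when
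\begin{equation}\label{eq:stable}
 \int_M\bigl(|\nabla\xi|^2+W''(u)\xi^2\bigr)\ge0\qquad\text{for all }\xi\in C^1_c(M).
\end{equation}
On a product $\Sigma\times\R$, the function $\tanh(t/\sqrt2)$ of the last coordinate is a stable solution. We show that in dimension three, under nonnegative Ricci curvature, there are no other examples with values in $(-1,1)$.

\subsection{The stable De Giorgi problem on manifolds}

De Giorgi~\cite{DeG} conjectured that monotone solutions of \eqref{eq:AC} in $\R^n$ have flat level sets when $n\le8$; see \cite{GG,AC,Savin,DKW}. The stable version asks the same of all bounded stable solutions when $n\le7$. It was recently proved in $\R^3$ by Chan, Fern\'andez-Real, Figalli, Florit-Simon and Serra~\cite{CFFFS}, and independently by Liu, Luo, Wang, Wei, Wei and Wu~\cite{LLW}. The preprint~\cite{OAI} treats $\R^n$ for $n\le7$.

On manifolds, the natural hypothesis is $\Ric\ge0$ and the natural conclusion is a splitting. Farina, Sire and Valdinoci~\cite{FSV} obtained rigidity results on parabolic manifolds. Farina, Mari and Valdinoci~\cite{FMV} proved that a nonconstant stable solution splits off a line, provided that either $M$ is parabolic and $\nabla u$ is bounded, or
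\begin{equation}\label{eq:FMV}
 \int_{B_R}|\nabla u|^2=o(R^2\log R).
\end{equation}
Their theorem allows general nonlinearities. It applies to all bounded solutions on surfaces, but in dimension three the available bound in \eqref{eq:FMV} is only $O(R^3)$. This leaves the following open.

\begin{problem}[Stable De Giorgi on three-manifolds]
Let $M$ be a complete three-manifold with $\Ric\ge0$, and let $u:M\to(-1,1)$ be a stable solution of \eqref{eq:AC}. Must $M$ split off a line, with $u$ depending only on that factor?
\end{problem}

\subsection{The connection to minimal surfaces}

The model is the theorem of Schoen and Yau~\cite{SY}. In a three-manifold with $\Ric\ge0$, a complete two-sided stable minimal surface is totally geodesic, and the Ricci curvature vanishes in its normal direction. No area bound is assumed. This fact underlies Liu's classification of such manifolds~\cite{Liu}.

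The idea of \cite{CFFFS} is to make the analogy effective. With the help of a positive solution of the linearized equation, \eqref{eq:stable} is turned into a geometric stability inequality on a surface, namely the zero set of $u$. An intrinsic area estimate in the spirit of Pogorelov~\cite{Pog} then gives quadratic area growth, and a logarithmic cutoff concludes. The errors in the first step are controlled by the Wang--Wei theory~\cite{WW}, according to which the zero set flattens at a polynomial rate away from a sparse bad set.

A curved ambient space gives no such rate. If the curvature of $M$ is unbounded, even the local regularity estimates for the zero set are no longer uniform. We therefore keep the strategy of \cite{CFFFS}, but apply it to a different surface.

\subsection{Main results}

Our first theorem answers the problem above.

\begin{thm}\label{thm:main}
Let $M$ be a complete connected three-manifold with $\Ric\ge0$, and let $u:M\to(-1,1)$ be a stable solution of \eqref{eq:AC}. Then there is an isometry $M\cong\Sigma\times\R$, with $\Sigma$ a complete surface of nonnegative curvature, under which
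\[
 u(y,t)=\tanh(t/\sqrt2).
\]
\end{thm}

The case $M=\R^3$ is the theorem of \cite{CFFFS,LLW}; we do not use it. Besides the strategy just described, the proof has two ingredients.
\begin{itemize}
\item \emph{A geometric stability inequality with no error terms.} We use a surface that locally minimizes area with weight $h^2$, where $h$ is a positive solution of the linearized equation, minus a volume term proportional to $uh^2$. The zeroth-order term in its second variation has a sign, and this sign is exactly Modica's gradient bound.
\item \emph{An alternative for the existence of that surface.} If the construction fails, then a Cheeger-type inequality holds. It is sharp for the heteroclinic, and it forces quadratic energy growth.
\end{itemize}

As a consequence we obtain a Frankel property, which was proved by Hiesmayr~\cite{Hie} on closed manifolds with positive Ricci curvature.

\begin{cor}\label{cor:frankel}
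Let $M$ be a complete connected noncompact three-manifold with $\Ric\ge0$ that does not split off a line, for instance one with $\Ric>0$ at some point. Then any two solutions $u_1,u_2:M\to(-1,1)$ of \eqref{eq:AC} agree at some point.
\end{cor}

\begin{proof}
Suppose that $u_1<u_2$. On each domain of a smooth exhaustion of $M$, minimize the energy among functions between $u_1$ and $u_2$ with boundary values $(u_1+u_2)/2$. Since the obstacles are solutions, the minimizer is a solution, and by the strong maximum principle it touches neither of them. It is therefore stable in its domain. A subsequence converges to a stable solution on $M$ with values in $(-1,1)$, and Theorem~\ref{thm:main} splits $M$.
\end{proof}

The same geometric inequality settles a question in spectral theory. Let $\Sigma$ be a smooth, complete, connected, oriented surface immersed in $\R^3$, with unit normal $\nu_\Sigma$ and principal curvatures $\kappa_1,\kappa_2$. Let $a>0$ satisfy $a\sup_\Sigma|\kappa_i|<1$ for $i=1,2$. The \emph{layer} of half-width $a$ is $N=\Sigma\times(-a,a)$, with the flat metric pulled back by $(y,t)\mapsto y+t\nu_\Sigma(y)$. Let $\lambda(N)$ be the bottom of the spectrum of its Dirichlet Laplacian. For a plane or a round sphere, $\lambda(N)=(\pi/2a)^2$.

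When $\Sigma$ is noncompact and \emph{asymptotically flat}, meaning that $\kappa_1,\kappa_2\to0$ at infinity, $N$ is called a quantum layer. Eigenvalues below $(\pi/2a)^2$ are its \emph{bound states}. Their existence was first studied by Duclos, Exner and Krej\v ci\v r\'ik~\cite{DEK}, and the following conjecture is discussed in \cite{LR}.

\begin{conjecture}
Every quantum layer over a non-planar surface with integrable Gauss curvature has a bound state.
\end{conjecture}

We prove it, without the integrability assumption.

\begin{thm}\label{thm:layer}
If $\Sigma$ is neither a plane nor a round sphere, then $\lambda(N)<(\pi/2a)^2$. In particular, every quantum layer over a non-planar surface has a bound state.
\end{thm}

\subsection{Related works}

The conjecture on layers was known when the total Gauss curvature is nonpositive, when the Gauss curvature is nonnegative, for sufficiently thin layers, and under various conditions on the ends of $\Sigma$; see \cite{DEK,CEK,LL,LR}. To our knowledge, the general case of positive total curvature had remained open.

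The surfaces we use are weighted versions of Gromov's $\mu$-bubbles~\cite{Gro}, as employed by Chodosh and Li~\cite{CL}. The square of a positive solution is the weight associated with Perelman's scalar curvature~\cite{Per}, and the computation in Proposition~\ref{prop:geom} is of a kind familiar in that subject. Bounds relating the width of a band to the bottom of a spectrum were proved by Hirsch, Kazaras, Khuri and Zhang~\cite{HKKZ}. In Section~\ref{sec:layer} we perturb the problem in a small ball in order to capture a minimizing surface there. This device goes back to Anderson and Rodr\'iguez~\cite{AR} and Liu~\cite{Liu}, and was used with $\mu$-bubbles by Zhu~\cite{Zhu}. Our contribution is to recognize Modica's bound as the sign condition for such surfaces, to prove the alternative of Section~\ref{sec:main}, and to deduce the two theorems.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the gradient bound and the facts we need about bubbles. Section~\ref{sec:geom} proves the geometric stability inequality. Theorems~\ref{thm:main} and~\ref{thm:layer} are proved in Sections~\ref{sec:main} and~\ref{sec:layer}, respectively. Appendix~\ref{sec:app} contains the area estimate.

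\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Multiplying the metric of $M$ by $1/2$ does not affect the sign of the Ricci curvature. We may therefore work with the equation
\begin{equation}\label{eq:AC2}
 \Delta u=-2u(1-u^2),\qquad |u|<1,
\end{equation}
whose heteroclinic is $\tanh t$ and whose linearized operator is $-\Delta+6u^2-2$. We set
\[
 s=1-u^2,\qquad P=s^2-|\nabla u|^2.
\]
For a surface $S$ with unit normal $\nu$, we write $\II$ for the second fundamental form, $\II^\circ$ for its trace-free part, $H=\Div_S\nu$ for the mean curvature, and $K$ for the Gauss curvature. The positive and negative parts of a function $f$ are $f_\pm\ge0$.

\subsection{The gradient bound}

The next lemma is due to Modica~\cite{Mod} in $\R^n$; for manifolds see Ratto and Rigoli~\cite{RR}. We include the short proof.

\begin{lem}\label{lem:modica}
Let $M$ be as in Theorem~\ref{thm:main}, and let $u$ solve \eqref{eq:AC2}. Then $P\ge0$. If $P$ vanishes at some point, then $M\cong\Sigma\times\R$ and $u=\tanh t$.
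\end{lem}

\begin{proof}
Write $u=\tanh\phi$ and $F=|\nabla\phi|^2-1$, so that $P=-s^2F$ and $\Delta\phi=2uF$. Bochner's formula gives
\begin{equation}\label{eq:bochner}
 \Delta F=2|D^2\phi|^2+2\Ric(\nabla\phi,\nabla\phi)+4u\nabla\phi\cdot\nabla F+4s(1+F)F.
\end{equation}
Since $|D^2\phi|^2\ge\frac43u^2F^2$ and $u^2+s=1$, we obtain
\[
 \Delta F\ge\tfrac83F^2-4\sqrt{1+F}\,|\nabla F|\qquad\text{on }\{F>0\}.
\]
For $R\ge1$, take a radial cutoff $0\le\zeta\le1$ that equals $1$ on $B_R$ and is supported in $B_{2R}$. By Laplacian comparison we can arrange that $|\nabla\zeta|^2\le C\zeta/R^2$ and $\Delta\zeta\ge-C/R^2$ in the barrier sense. At a positive maximum of $\zeta F$ we have $\zeta\nabla F=-F\nabla\zeta$ and $\Delta(\zeta F)\le0$, using Calabi's trick at cut points. Hence
\[
 \tfrac83\,\zeta F\le CR^{-2}+CR^{-1}\sqrt{1+\zeta F}.
\]
Thus $F\le C/R$ on $B_R$, and letting $R\to\infty$ gives $F\le0$.

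By \eqref{eq:bochner}, $F$ is a subsolution of a linear equation with locally bounded coefficients. If it vanishes somewhere, the strong maximum principle gives $F\equiv0$. Then \eqref{eq:bochner} yields $D^2\phi\equiv0$, and the flow of the parallel unit field $\nabla\phi$ identifies $M$ with $\{\phi=0\}\times\R$.
\end{proof}

We will use two identities, which follow directly from \eqref{eq:AC2}:
\begin{align}
 (-\Delta+6u^2-2)\,s&=-2P,\label{eq:id1}\\
 (-\Delta+6u^2-8u+2)\,(1+u)^2&=2P.\label{eq:id2}
\end{align}
Recall also that for smooth functions $Z$ and $U$, and a compactly supported Lipschitz function $\eta$,
\begin{equation}\label{eq:product}
 \int|\nabla(Z\eta)|^2+UZ^2\eta^2=\int Z^2|\nabla\eta|^2+Z(-\Delta Z+UZ)\,\eta^2.
\end{equation}
Taking $Z=s$ and using \eqref{eq:id1}, we find that every stable solution satisfies
\begin{equation}\label{eq:stabP}
 2\int_M sP\,\eta^2\le\int_M s^2|\nabla\eta|^2.
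\end{equation}

\subsection{Bubbles}

Let $N$ be a connected Riemannian three-manifold without boundary, not necessarily complete. Let $h>0$ and $\mu$ be smooth functions on $N$.

\begin{defn}[Bubble]
For a set $\Omega$ of locally finite perimeter and an open set $U\Subset N$, put
\[
 \mathcal F(\Omega;U)=\int_{\partial^*\Omega\cap U}h^2-\int_{\Omega\cap U}\mu h^2 .
\]
We call $\Omega$ a \emph{bubble} for $(h,\mu)$ if $\mathcal F(\Omega;U)\le\mathcal F(\Omega';U)$ whenever $\Omega\triangle\Omega'\Subset U\Subset N$.
\end{defn}

The first term of $\mathcal F$ is the perimeter in the metric multiplied by $h^2$. Bubbles are thus almost minimizers of perimeter, and the classical theory in dimension three gives the following; see \cite[Part~III]{Maggi} and \cite{Morgan}.

\begin{lem}[Regularity and compactness]\label{lem:gmt}
\leavevmode
\begin{enumerate}
\item[(i)] After modifying a bubble $\Omega$ on a null set, $\partial\Omega$ is a smooth embedded surface that is closed in $N$. It is nonempty if both $\Omega$ and $N\setminus\Omega$ have positive volume.
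\item[(ii)] Let $N_j\uparrow N$ be open sets, let $h_j\to h$ in $C^\infty_{\rm loc}(N)$, and let $\Omega_j$ be a bubble for $(h_j,\mu)$ in $N_j$. Then the areas of $\partial\Omega_j$ are locally uniformly bounded. A subsequence of $\Omega_j$ converges in $L^1_{\rm loc}$ to a bubble $\Omega$ for $(h,\mu)$, and $\partial\Omega_j\to\partial\Omega$ locally smoothly, with multiplicity one.
\end{enumerate}
\end{lem}

We construct bubbles as follows. Fix a set $\Omega_0$ with smooth boundary and an exhaustion of $N$ by smooth open sets $U_1\Subset U_2\Subset\cdots$. By the direct method there is
\begin{equation}\label{eq:approx}
 \text{a minimizer $\Omega_j$ of $\mathcal F(\,\cdot\,;U_{j+1})$ among the sets that agree with $\Omega_0$ outside $U_j$.}
\end{equation}
By Lemma~\ref{lem:gmt}, a subsequence converges to a bubble. The difficulty in each application is to show that its boundary is nonempty and complete.

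\section{A geometric form of stability}\label{sec:geom}

Throughout this section $h>0$ solves
\[
 \Delta h=Vh\qquad\text{in }N
\]
for some smooth function $V$. We let $\Omega$ be a bubble for $(h,\mu)$, and $S$ a connected component of $\partial\Omega$ with outer unit normal $\nu$. On $S$ we define
\begin{equation}\label{eq:Gamma}
 \Gamma=\tfrac12\mu^2+\partial_\nu\mu-2V.
\end{equation}

\begin{prop}[Geometric stability]\label{prop:geom}
For every compactly supported Lipschitz function $\varphi$ on $S$,
\begin{equation}\label{eq:geom}
 \int_S\bigl(|\II^\circ|^2+\Ric(\nu,\nu)+\Gamma\bigr)\varphi^2\le2\int_S|\nabla_S\varphi|^2.
\end{equation}
\end{prop}

\begin{proof}
Let $b=\log h$ and $b_\nu=\partial_\nu b$. Under a deformation of $S$ with normal speed $f$, the derivative of $\mathcal F$ is $\int_S(H+2b_\nu-\mu)fh^2$. Hence
\begin{equation}\label{eq:EL}
 H+2b_\nu=\mu\qquad\text{on }S.
\end{equation}
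The derivative of $H+2b_\nu-\mu$ under the same deformation is
\[
 -\Delta_Sf-2\nabla_Sb\cdot\nabla_Sf-\bigl(|\II|^2+\Ric(\nu,\nu)-2D^2b(\nu,\nu)+\partial_\nu\mu\bigr)f.
\]
Multiply this by $fh^2$ and integrate by parts. By minimality, the result is nonnegative. With $f=\varphi/h$ this reads
\begin{equation}\label{eq:second}
 \int_S\bigl(|\II|^2+\Ric(\nu,\nu)-2D^2b(\nu,\nu)+\partial_\nu\mu\bigr)\varphi^2
 \le\int_S|\nabla_S\varphi-\varphi\nabla_Sb|^2.
\end{equation}

We now use the equation for $h$. Since $\Delta b=V-|\nabla b|^2$ and $\Delta b=\Delta_Sb+Hb_\nu+D^2b(\nu,\nu)$,
\[
 -2D^2b(\nu,\nu)=-2V+2b_\nu(b_\nu+H)+2\Delta_Sb+2|\nabla_Sb|^2.
\]
By \eqref{eq:EL},
\[
 2b_\nu(b_\nu+H)=\tfrac12(\mu-H)(\mu+H)=\tfrac12\mu^2-\tfrac12H^2.
\]
Because $S$ is two-dimensional, $|\II|^2-\frac12H^2=|\II^\circ|^2$. We substitute these relations in \eqref{eq:second} and integrate $\varphi^2\Delta_Sb$ by parts. The left side of \eqref{eq:geom} is then at most
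\[
 \int_S|\nabla_S\varphi|^2+2\varphi\nabla_S\varphi\cdot\nabla_Sb-\varphi^2|\nabla_Sb|^2\le2\int_S|\nabla_S\varphi|^2.\qedhere
\]
\end{proof}

To exploit \eqref{eq:geom} we need to compare area with curvature. The following is the version for geodesic discs of \cite[Lemma~5.3]{CFFFS}. It goes back to Pogorelov~\cite{Pog}, and we prove it in Appendix~\ref{sec:app}.

\begin{lem}[Area and curvature]\label{lem:area}
Let $S$ be a complete connected surface. Let $d$ be the intrinsic distance from a point of $S$, and let $\Theta(r)$ be the area of $\{d<r\}$. Then
\[
 \Theta(r)\le\pi r^2+\frac12\int_SK_-\,(r-d)_+^2\qquad\text{for all }r>0.
\]
\end{lem}

\begin{prop}[Geometric stability without the gradient term]\label{prop:rigid}
Assume that $\Ric\ge0$ on $N$, that $S$ is complete, and that $\gamma:=\int_S\Gamma_-<\infty$. Then
\begin{equation}\label{eq:rigid}
 \int_S\bigl(|\II^\circ|^2+\Gamma\bigr)\le0.
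\end{equation}
\end{prop}

\begin{proof}
\noindent\textbf{Step 1.} Quadratic area growth.
Let $e_1,e_2$ be an orthonormal frame of $TS$. In dimension three, the ambient sectional curvature of $TS$ equals $\frac12(\Ric(e_1,e_1)+\Ric(e_2,e_2)-\Ric(\nu,\nu))$. Also $\det\II=\frac14H^2-\frac12|\II^\circ|^2$. The Gauss equation therefore gives
\[
 K_-\le\tfrac12\bigl(|\II^\circ|^2+\Ric(\nu,\nu)\bigr).
\]
Since $S$ is complete, $\varphi=(r-d)_+$ is admissible in \eqref{eq:geom}, and we obtain
\[
 \int_SK_-(r-d)_+^2\le\Theta(r)+\tfrac12\gamma r^2.
\]
By Lemma~\ref{lem:area}, $\Theta(r)\le\pi r^2+\frac12\Theta(r)+\frac14\gamma r^2$. Hence $\Theta(r)\le(2\pi+\gamma/2)r^2$.

\smallskip
\noindent\textbf{Step 2.} Logarithmic cutoff.
For $R\ge2$, let
\begin{equation}\label{eq:log}
 \varphi_R=\min\Bigl\{1,\Bigl(2-\frac{\log d}{\log R}\Bigr)_+\Bigr\}.
\end{equation}
Summing over dyadic annuli and using Step~1 gives $\int_S|\nabla_S\varphi_R|^2\le C/\log R$. As $\varphi_R\to1$ pointwise, \eqref{eq:geom} and Fatou's lemma yield $\int_S(|\II^\circ|^2+\Gamma_+)\le\gamma$. This is \eqref{eq:rigid}.
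\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $u$ be a stable solution of \eqref{eq:AC2} on $M$. By Lemma~\ref{lem:modica}, it suffices to reach a contradiction from the assumption
\begin{equation}\label{eq:Ppos}
 P>0\qquad\text{everywhere on }M.
\end{equation}
If $M$ is compact, we take $\eta\equiv1$ in \eqref{eq:stabP} and are done. So let $M$ be noncompact. By \cite[Theorem~1]{FCS}, stability provides a smooth function $h>0$ with $\Delta h=Vh$. Here and below,
\[
 V=6u^2-2,\qquad\mu=4u.
\]
For these choices, the quantity \eqref{eq:Gamma} is
\begin{equation}\label{eq:GammaAC}
 \Gamma=8u^2+4\partial_\nu u-12u^2+4=4(s+\partial_\nu u)\ge4(s-|\nabla u|)>0,
\end{equation}
where the last inequality is \eqref{eq:Ppos}. The boundary of a bubble is closed in $M$, so its components are complete. Proposition~\ref{prop:rigid} and \eqref{eq:GammaAC} therefore show that
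\begin{equation}\label{eq:nobubble}
 \text{every bubble for $(h,4u)$ has empty boundary.}
\end{equation}
We turn this into an inequality.

\begin{lem}[A Cheeger-type inequality]\label{lem:cheeger}
After replacing $u$ by $-u$ if necessary, every compactly supported Lipschitz function $\chi\ge0$ satisfies
\begin{equation}\label{eq:cheeger}
 \int_M4u\,\chi\,h^2\le\int_M|\nabla\chi|\,h^2.
\end{equation}
\end{lem}

\begin{proof}
For a bounded set $F$ of finite perimeter, write
\[
 \Per(F)=\int_{\partial^*F}h^2,\qquad m(F)=\int_F4uh^2.
\]
If $m(F)\le\Per(F)$ for all such $F$, the coarea formula gives \eqref{eq:cheeger}. If $-m(F)\le\Per(F)$ for all such $F$, it gives \eqref{eq:cheeger} for $-u$, which has the same $V$ and $h$. Suppose that neither holds. Then there are bounded sets $F_\pm$ and $\delta>0$ with
\[
 \Per(F_+)-m(F_+)\le-\delta,\qquad\Per(F_-)+m(F_-)\le-\delta.
\]
Let $\Omega_j$ be as in \eqref{eq:approx} with $\Omega_0=\varnothing$, so that $\Omega_j$ minimizes $\Per-m$ among subsets of $U_j$. Take $j$ so large that $F_\pm\subset U_j$. We use the standard inequalities
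\begin{align*}
 \Per(\Omega_j\cap F_+)+\Per(\Omega_j\cup F_+)&\le\Per(\Omega_j)+\Per(F_+),\\
 \Per(F_-\setminus\Omega_j)+\Per(\Omega_j\setminus F_-)&\le\Per(\Omega_j)+\Per(F_-).
\end{align*}
Comparing $\Omega_j$ with $\Omega_j\cup F_+$ in the first, and with $\Omega_j\setminus F_-$ in the second, we get
\[
 (\Per-m)(\Omega_j\cap F_+)\le-\delta,\qquad(\Per+m)(F_-\setminus\Omega_j)\le-\delta.
\]
In particular, $m(\Omega_j\cap F_+)\ge\delta$ and $m(F_-\setminus\Omega_j)\le-\delta$. Both bounds pass to the $L^1_{\rm loc}$ limit. The limiting bubble and its complement then have positive volume, so its boundary is nonempty. This contradicts \eqref{eq:nobubble}.
\end{proof}

The next step removes $h$ from \eqref{eq:cheeger}. It follows the classical passage from an isoperimetric constant to an eigenvalue bound~\cite{Che}, but keeps the defect in the Cauchy--Schwarz inequality.

\begin{lem}\label{lem:defect}
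Let $\eta\ge0$ be Lipschitz and compactly supported. Set
\[
 \zeta=(1+u)^2\eta,\qquad I=\int_M(1+u)^4|\nabla\eta|^2+2(1+u)^2P\eta^2.
\]
Then
\begin{equation}\label{eq:defect}
 8\int_M(1-u)\zeta^2\le I+4\Bigl(I\int_M\zeta^2\Bigr)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $Y=\nabla\zeta-\zeta\nabla\log h$. Taking $\chi=\zeta^2/h^2$ in \eqref{eq:cheeger} gives
\begin{equation}\label{eq:cheegerY}
 \int_M\zeta\,(2u\zeta-|Y|)\le0.
\end{equation}
Since $\Delta h=Vh$, an integration by parts gives $\int|Y|^2=\int|\nabla\zeta|^2+V\zeta^2$. Moreover, by \eqref{eq:id2} and \eqref{eq:product},
\[
 I=\int_M|\nabla\zeta|^2+(V+4-8u)\zeta^2.
\]
Put $D=2\zeta-|Y|$. Expanding the square, we find
\begin{equation}\label{eq:D}
 \int_MD^2=I+4\int_M\zeta\,(2u\zeta-|Y|)=I+4\int_M\zeta D-8\int_M(1-u)\zeta^2.
\end{equation}
The first equality and \eqref{eq:cheegerY} give $\int D^2\le I$. The second gives $8\int(1-u)\zeta^2\le I+4\int\zeta D$. Now \eqref{eq:defect} follows from the Cauchy--Schwarz inequality.
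\end{proof}

\begin{prop}[Quadratic energy growth]\label{prop:growth}
Let $x_0\in M$. There is a universal constant $C$ such that
\[
 \int_{B_R(x_0)}s\le CR^2\qquad\text{for all }R\ge2.
\]
\end{prop}

\begin{proof}
Let $\eta=\exp(-\operatorname{dist}(\cdot,x_0)/R)$, so that $|\nabla\eta|\le\eta/R$, and set
\[
 A=\int_M\eta^2,\qquad E=\int_Ms\,\eta^2\le A.
\]
Bishop's volume comparison gives $A\le CR^3$. The functions $u$, $\nabla u$ and $P$ are bounded, by Lemma~\ref{lem:modica}. Approximating $\eta$ by $(\eta-\varepsilon)_+$, we may therefore use it in \eqref{eq:stabP}, in \eqref{eq:defect}, and in the integration by parts below.

\smallskip
\noindent\textbf{Step 1.} The left side of \eqref{eq:defect} controls $E$.
By Lemma~\ref{lem:modica} we have $|\nabla s|\le2s$ and
\[
 \Delta s=4u^2s-2|\nabla u|^2\ge4s-6s^2.
\]
Multiplying by $\eta^2$ and integrating gives $4E-6\int s^2\eta^2\le4E/R\le2E$, that is, $E\le3\int s^2\eta^2$. Since $s^2\le\frac16s+36s^4$ and $s^4\le8(1-u)(1+u)^4$, we conclude that
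\begin{equation}\label{eq:Elow}
 E\le216\int_Ms^4\eta^2\le C\int_M(1-u)\zeta^2.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} Estimate of $I$.
By \eqref{eq:stabP}, $\int sP\eta^2\le E/R^2$. Since $0\le P\le s^2$, we have $P\le(sP)^{2/3}$. H\"older's inequality then gives $\int P\eta^2\le(E/R^2)^{2/3}A^{1/3}$. Writing $\theta=E/A\le1$, we obtain
\begin{equation}\label{eq:Iup}
 I\le CA\bigl(R^{-2}+\theta^{2/3}R^{-4/3}\bigr).
\end{equation}

\smallskip
\noindent\textbf{Step 3.} Conclusion.
We have $I\le CA$ and $\int\zeta^2\le16A$, so \eqref{eq:defect} and \eqref{eq:Elow} give $E\le C\sqrt{IA}$. By \eqref{eq:Iup},
\[
 \theta\le C\bigl(R^{-1}+\theta^{1/3}R^{-2/3}\bigr).
\]
Young's inequality yields $\theta\le C/R$. Hence $E\le CA/R\le CR^2$, and the claim follows because $\eta\ge e^{-1}$ on $B_R(x_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:Ppos}. In \eqref{eq:stabP}, take $\eta$ to be the cutoff \eqref{eq:log} with $d=\operatorname{dist}(\cdot,x_0)$. Since $s^2\le s$, Proposition~\ref{prop:growth} gives
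\[
 2\int_{B_R(x_0)}sP\le\frac{C}{\log R}.
\]
Letting $R\to\infty$, we find $P\equiv0$, which contradicts \eqref{eq:Ppos}. So $P$ vanishes somewhere, and Lemma~\ref{lem:modica} gives $M\cong\Sigma\times\R$ and $u=\tanh t$. The surface $\Sigma$ is complete, and its curvature is nonnegative because $\Ric\ge0$. Returning to the original metric replaces $t$ by $t/\sqrt2$.
\end{proof}

\begin{remark}
The dimension enters in the identity $|\II|^2-\frac12H^2=|\II^\circ|^2$, in Proposition~\ref{prop:rigid}, and in the bound $A\le CR^3$. We make no claim in higher dimensions, or for other potentials $W$.
\end{remark}

\section{Proof of Theorem~\ref{thm:layer}}\label{sec:layer}

After scaling, we may take $a=\pi/2$. We assume that $\lambda(N)\ge1$, that is,
\begin{equation}\label{eq:layerstab}
 \int_N|\nabla\xi|^2-\xi^2\ge0\qquad\text{for all }\xi\in H^1_0(N),
\end{equation}
and we show that every point of $\Sigma$ is umbilic. Inequality \eqref{eq:layerstab} takes the place of stability.

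The metric of $\overline N=\Sigma\times[-\frac\pi2,\frac\pi2]$ is uniformly equivalent to the product metric, so $\overline N$ is a complete manifold with smooth boundary. Also $|\nabla t|=1$. Fix a nonzero function $\chi\in C_c^\infty(N)$ with $\chi\ge0$. For $\varepsilon\in(0,1]$, put
\[
 V_\varepsilon=-1+\varepsilon\chi,\qquad L=-\Delta+V_\varepsilon,\qquad\mu=2\tan t.
\]
The perturbation $\varepsilon\chi$ allows us to choose a weight that does not vanish on $\partial N$.

\begin{lem}\label{lem:weight}
There is $h_\varepsilon\in C^\infty(\overline N)$ with $Lh_\varepsilon=0$ in $N$ and $h_\varepsilon>0$ on $\overline N$.
\end{lem}

\begin{proof}
Exhaust $\Sigma$ by smooth bounded connected domains $D_j$, with $D_j=\Sigma$ if $\Sigma$ is compact, and let $N_j=D_j\times(-\frac\pi2,\frac\pi2)$. Fix $\Psi\in C_c^\infty(\overline N)$ with $\Psi\ge0$, and take $j$ large. By \eqref{eq:layerstab}, the quadratic form of $L$ on $H_0^1(N_j)$ is at least $\varepsilon\int\chi\xi^2$. Since first eigenfunctions do not vanish in the interior, the first Dirichlet eigenvalue of $L$ in $N_j$ is positive. Hence there is $v_j\ge0$ with $Lv_j=0$ and $v_j-\Psi\in H^1_0(N_j)$.

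Let $m_j=\min_{\supp\chi}v_j$. We use the Harnack inequality together with its boundary version, Carleson's estimate~\cite{CFMS}. The latter bounds a nonnegative solution that vanishes on a smooth piece of the boundary by its value at a nearby interior point. We apply it in small boundary neighborhoods, after subtracting from $v_j$ the solution that equals $\Psi$ on $\partial N$ and zero on the rest of the boundary. This gives, for every compact set $\mathcal K\subset\overline N$ and all large $j$,
\[
 \sup_{\mathcal K}v_j\le C_{\mathcal K}(1+m_j).
\]
Testing the equation with $v_j-\Psi$, we obtain
\[
 \varepsilon\int\chi(v_j-\Psi)^2\le-\int(v_j-\Psi)L\Psi\le C(1+m_j).
\]
Thus $m_j^2\le C(1+m_j)$, with $C$ independent of $j$, and the $v_j$ are locally bounded. By elliptic estimates up to the boundary, a subsequence converges to a nonnegative solution $v\in C^\infty(\overline N)$ with $v=\Psi$ on $\partial N$.

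Finally, apply this construction to countably many functions $\Psi$ whose positivity sets cover $\partial N$. Add the resulting solutions, with positive coefficients so small that the series converges in $C^\infty_{\rm loc}(\overline N)$. The sum is positive on $\partial N$, and it is positive in $N$ by the strong maximum principle.
\end{proof}

\begin{lem}\label{lem:layerbubble}
There is a bubble $\Omega_\varepsilon\subset N$ for $(h_\varepsilon,\mu)$ whose boundary is nonempty and complete.
\end{lem}

\begin{proof}
Write $h=h_\varepsilon$, and let $\Omega_j$ be as in \eqref{eq:approx} with $\Omega_0=\{t>0\}$. Fix a point $z$ of the upper face $\{t=\pi/2\}$. Near $z$ we identify $\overline N$ with one side of a smooth surface in $\R^3$, and we choose a small closed ball $\overline B_r(c)$ that meets this side only at $z$. For small $\sigma>0$, let
\[
 F=B_{r+\sigma}(c)\cap N,\qquad X(x)=\frac{x-c}{|x-c|}.
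\]
As $\sigma\to0$, the set $F$ shrinks to $z$, where $\mu\to+\infty$. On the other hand, $h^{-2}\Div(h^2X)$ stays bounded near $z$, by Lemma~\ref{lem:weight}. So we can fix $\sigma$, independently of $j$, such that
\[
 F\subset\{t>0\}\qquad\text{and}\qquad\Div(h^2X)<\mu h^2\quad\text{in }F.
\]
The set $\Omega_j\cup F$ is a competitor in \eqref{eq:approx}, and $F\setminus\Omega_j\subset U_j\Subset N$. The unit field $X$ is the outer normal of $F$ on $\partial F\cap N$. The divergence theorem on $F\setminus\Omega_j$ therefore gives
\[
 0\le\mathcal F(\Omega_j\cup F;U_{j+1})-\mathcal F(\Omega_j;U_{j+1})\le\int_{F\setminus\Omega_j}\bigl(\Div(h^2X)-\mu h^2\bigr).
\]
Hence $F\subset\Omega_j$ up to a null set, for every $j$. Exchanging $t$ with $-t$ and $\Omega_j$ with its complement, we see that each point of the lower face has a fixed neighborhood that is disjoint from every $\Omega_j$.

Let $\Omega_\varepsilon$ be the limiting bubble. It contains a neighborhood of the upper face and avoids a neighborhood of the lower one. Its boundary is thus nonempty and closed in $\overline N$, hence complete.
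\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layer}]
\noindent\textbf{Step 1.} The bubbles are almost umbilic and almost parallel to $\Sigma$.
For the present choice of $V_\varepsilon$ and $\mu$, the quantity \eqref{eq:Gamma} is
\[
 \Gamma=2\tan^2t+\frac{2\,\partial_\nu t}{\cos^2t}+2-2\varepsilon\chi=\frac{2(1+\partial_\nu t)}{\cos^2t}-2\varepsilon\chi,
\]
and $1+\partial_\nu t\ge0$. Thus $\Gamma_-\le2\varepsilon\chi$ is integrable on $\partial\Omega_\varepsilon$. Applying Proposition~\ref{prop:rigid} to each component and summing, we obtain
\begin{equation}\label{eq:almost}
 \int_{\partial\Omega_\varepsilon}|\II^\circ|^2+2(1+\partial_\nu t)\le2\varepsilon\int_{\partial\Omega_\varepsilon}\chi.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} Some level surface of $t$ has an umbilic point lying over the projection of $\supp\chi$ to $\Sigma$.

Suppose first that $\partial\Omega_\varepsilon$ misses $\supp\chi$ for some $\varepsilon$. Then \eqref{eq:almost} gives $\nu=-\nabla t$ and $\II^\circ=0$. Each component of $\partial\Omega_\varepsilon$ is therefore open and closed in a level surface $\Sigma\times\{t_0\}$. Since $\Sigma$ is connected, that whole level surface is umbilic.

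Otherwise, $\partial\Omega_\varepsilon$ meets $\supp\chi$ for every $\varepsilon$. Multiplying $h_\varepsilon$ by a constant does not change its bubbles, so we may normalize it to equal $1$ at a fixed point of $N$. By the Harnack inequality and interior estimates, $h_\varepsilon$ converges in $C^\infty_{\rm loc}(N)$ to a positive function along a sequence $\varepsilon\to0$. By Lemma~\ref{lem:gmt}(ii), the right side of \eqref{eq:almost} tends to zero along this sequence. Moreover, a subsequence of $\partial\Omega_\varepsilon$ converges locally smoothly to a surface through a point of $\supp\chi$. On this surface $\nu=-\nabla t$ and $\II^\circ=0$, so near that point it is an umbilic piece of a level surface.

\smallskip
\noindent\textbf{Step 3.} Conclusion.
Up to sign, the principal curvatures of $\Sigma\times\{t\}$ are $\kappa_i/(1-t\kappa_i)$. They coincide exactly when $\kappa_1=\kappa_2$. By Step~2, $\Sigma$ has an umbilic point in the projection of $\supp\chi$. Since $\chi$ was arbitrary, umbilic points are dense, and $\Sigma$ is totally umbilic. Being complete and connected, it is a plane or a round sphere. This proves the first assertion.

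For the second, let $\Sigma$ be noncompact and asymptotically flat. We recall why the essential spectrum lies in $[(\pi/2a)^2,\infty)$; see \cite{DEK,CEK}. The Jacobian $(1-t\kappa_1)(1-t\kappa_2)$ tends to $1$ at infinity. Given $\delta>0$, the one-dimensional Poincar\'e inequality on normal segments therefore bounds the Rayleigh quotient from below by $(1-\delta)(\pi/2a)^2$ over the complement of a large compact subset of $\Sigma$. Neumann bracketing gives the claim. If $\Sigma$ is not a plane, then $\lambda(N)<(\pi/2a)^2$ lies below the essential spectrum, so it is an isolated eigenvalue.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:area}}\label{sec:app}

\begin{proof}
Use geodesic polar coordinates $(\rho,\vartheta)$ about the base point. Let $c(\vartheta)\in(0,\infty]$ be the cut time in the direction $\vartheta$, and let $J\,d\rho\,d\vartheta$ be the area element. For $0<\rho<c(\vartheta)$ we have $d=\rho$ and $J>0$, and
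\[
 \partial_\rho^2J=-KJ\le K_-J,\qquad J(0,\vartheta)=0,\qquad\partial_\rho J(0,\vartheta)=1.
\]
Integrating twice gives
\[
 J(\rho,\vartheta)\le\rho+\int_0^\rho(\rho-\tau)\,(K_-J)(\tau,\vartheta)\,d\tau.
\]
Let $\ell=\min\{r,c(\vartheta)\}$. One more integration and Fubini's theorem yield
\[
 \int_0^\ell J(\rho,\vartheta)\,d\rho\le\frac{r^2}2+\frac12\int_0^\ell(r-\tau)^2\,(K_-J)(\tau,\vartheta)\,d\tau.
\]
The cut locus has zero area, so integrating over $\vartheta\in[0,2\pi)$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}
\scriptsize

\bibitem{AC} L.~Ambrosio and X.~Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000).

\bibitem{AR} M.~Anderson and L.~Rodr\'iguez, \emph{Minimal surfaces and 3-manifolds of non-negative Ricci curvature}, Math. Ann. 284 (1989).

\bibitem{CFMS} L.~Caffarelli, E.~Fabes, S.~Mortola and S.~Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981).

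\bibitem{CEK} G.~Carron, P.~Exner and D.~Krej\v ci\v r\'ik, \emph{Topologically nontrivial quantum layers}, J. Math. Phys. 45 (2004).

\bibitem{CFFFS} H.~Chan, X.~Fern\'andez-Real, A.~Figalli, E.~Florit-Simon and J.~Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem{Che} J.~Cheeger, \emph{A lower bound for the smallest eigenvalue of the Laplacian}, in Problems in Analysis, Princeton Univ. Press, 1970.

\bibitem{CL} O.~Chodosh and C.~Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).

\bibitem{DeG} E.~De Giorgi, \emph{Convergence problems for functionals and operators}, in Recent Methods in Nonlinear Analysis (Rome, 1978), Pitagora, 1979.

\bibitem{DKW} M.~del Pino, M.~Kowalczyk and J.~Wei, \emph{On De Giorgi's conjecture in dimension $N\ge9$}, Ann. of Math. 174 (2011).

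\bibitem{DEK} P.~Duclos, P.~Exner and D.~Krej\v ci\v r\'ik, \emph{Bound states in curved quantum layers}, Comm. Math. Phys. 223 (2001).

\bibitem{FMV} A.~Farina, L.~Mari and E.~Valdinoci, \emph{Splitting theorems, symmetry results and overdetermined problems for Riemannian manifolds}, Comm. Partial Differential Equations 38 (2013).

\bibitem{FSV} A.~Farina, Y.~Sire and E.~Valdinoci, \emph{Stable solutions of elliptic equations on Riemannian manifolds}, J. Geom. Anal. 23 (2013).

\bibitem{FCS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{GG} N.~Ghoussoub and C.~Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. 311 (1998).

\bibitem{Gro} M.~Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{Hie} F.~Hiesmayr, \emph{Rigidity of low index solutions on $S^3$ via a Frankel theorem for the Allen--Cahn equation}, preprint, 2020.

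\bibitem{HKKZ} S.~Hirsch, D.~Kazaras, M.~Khuri and Y.~Zhang, \emph{Spectral torical band inequalities and generalizations of the Schoen--Yau black hole existence theorem}, Int. Math. Res. Not. (2024).

\bibitem{LL} C.~Lin and Z.~Lu, \emph{Existence of bound states for layers built over hypersurfaces in $\R^{n+1}$}, J. Funct. Anal. 244 (2007).

\bibitem{Liu} G.~Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).

\bibitem{LLW} Y.~Liu, T.~Luo, K.~Wang, J.~Wei, Y.~Wei and K.~Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

\bibitem{LR} Z.~Lu and J.~Rowlett, \emph{On the discrete spectrum of quantum layers}, J. Math. Phys. 53 (2012).

\bibitem{Maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press, 2012.

\bibitem{Mod} L.~Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

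\bibitem{Morgan} F.~Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{OAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint, 2026, github.com/openai/math.

\bibitem{Per} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Pog} A.~V.~Pogorelov, \emph{On the stability of minimal surfaces}, Dokl. Akad. Nauk SSSR 260 (1981).

\bibitem{RR} A.~Ratto and M.~Rigoli, \emph{Gradient bounds and Liouville's type theorems for the Poisson equation on complete Riemannian manifolds}, T\^ohoku Math. J. 47 (1995).

\bibitem{Savin} O.~Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009).

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982.

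\bibitem{WW} K.~Wang and J.~Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019).

\bibitem{Zhu} J.~Zhu, \emph{Rigidity results for complete manifolds with nonnegative scalar curvature}, J. Differential Geom. 125 (2023).

\end{thebibliography}
\end{document}
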